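# Quasi-isometries between random subsets of hyperbolic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abért asked whether two independent random subsets of a Cayley graph are almost surely quasi-isometric. We answer this question for every cocompact lattice in a rank one simple Lie group, and for Poisson processes in every rank one symmetric space of noncompact type. In the hyperbolic plane the answer is yes. In fact, two i.i.d. colourings of a surface group are almost surely related by a colour-preserving bi-Lipschitz bijection. In every other rank one space, including hyperbolic 3-space, almost surely neither sample embeds quasi-isometrically in the other. The planar proof adapts the contraction of mismatch potentials that Athreya and Troscheit introduced for Galton–Watson trees. The obstruction in higher dimensions combines the differentiability of quasiconformal maps with an entropy bound.

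# Part 1. Introduction and main results

## 1. Introduction

**Random subsets.** Retain each vertex of a Cayley graph independently with a fixed probability, and give the retained set the metric of the ambient graph. This set has holes of every size, and a quasi-isometry between two such sets has to respect all of them at once. Abért [1] asked whether two independent random subsets of $\mathbb Z$ are almost surely quasi-isometric, and what happens in other Cayley graphs. Peled [18] describes the history of this question and of its variants due to Szegedy and Benjamini.

**Known cases.** Following quantitative work of Peled [18], Basu–Sly [6] gave a positive answer on the line. Basu–Sidoravicius–Sly [5] constructed Lipschitz embeddings between independent Bernoulli fields on $\mathbb Z^2$. Benjamini–Braverman–Tzalik–Zakharov [7] studied the distortion between finite samples of an interval. Athreya–Troscheit [3] proved a matching theorem for random labellings of the binary tree and used it to classify Galton–Watson trees. On the negative side, Li–Yu–Zheng [14] showed that independent Bernoulli subsets of a product of two regular trees are almost surely not quasi-isometric. They conjecture the same throughout higher rank.

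**Hyperbolic spaces.** These results suggest that samples are flexible in rank one and rigid in higher rank. To our knowledge, the question had not been decided in any rank one symmetric space. We decide it in all of them, and find that only the plane is flexible.

### 1.1. The classification

Let $M$ be a rank one symmetric space of noncompact type, that is, a real, complex or quaternionic hyperbolic space or the octonionic hyperbolic plane. A *sample of $M$* is one of the following random sets, with the metric of its ambient space:

- a Poisson process in $M$ of constant positive intensity;
- a Bernoulli subset, with parameter in $(0,1)$, of a connected bounded-degree graph quasi-isometric to $M$.

**Theorem 1.1 (Classification in rank one).** *Let $X$ and $Y$ be independent samples of $M$, possibly with different laws.*

1. *If $M$ is the real hyperbolic plane $\mathbb H^2$, then $X$ and $Y$ are almost surely quasi-isometric.*
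2. *Otherwise, there is almost surely no quasi-isometric embedding of $X$ into $Y$.*

**Colourings.** In the plane we prove more. The quasi-isometry can be made bijective, and it can match any finite number of colours simultaneously.

**Theorem 1.2 (Planar matching theorem).** *Let $G,G'$ be connected bounded-degree graphs quasi-isometric to $\mathbb H^2$, and let $\mu,\mu'$ be probability measures of full support on a finite set $\Sigma$. Let $x$ and $y$ be i.i.d. colourings of the vertices of $G$ and $G'$ with laws $\mu$ and $\mu'$. Almost surely, there is a bi-Lipschitz bijection $F\colon G\to G'$ with $y\circ F=x$.*

A cocompact lattice is quasi-isometric to its symmetric space, so the two theorems give the following answer to Abért's question.

**Corollary 1.3 (Cocompact lattices).** *Let $\Gamma$ be a cocompact lattice in $\operatorname{Isom}(M)$. Two independent Bernoulli subsets of $\Gamma$, with parameters in $(0,1)$, are almost surely bi-Lipschitz equivalent if $M=\mathbb H^2$. Otherwise they are almost surely not quasi-isometric.*

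### 1.2. Ideas of the proof

**Contracting potentials.** The method for Theorem 1.2 comes from [3]. There, a labelled subtree is weighted by an inverse power of the probability that a random partner matches it. The choice between two pairings of the children contracts the resulting potential, and two simultaneous difficulties contribute only at second order. We use an inverse-probability potential in the same way.

**From trees to the plane.** The plane has no automorphisms exchanging subtrees, and neighbouring pieces must be matched consistently along entire rays. We replace exchanges by sideways shifts. The rays force us to use sites that can supply a partner for *every* sufficiently easy configuration. We therefore sum the potential over a cover of all configurations, where [3] averages it over a random one. A shift then has two uses: it makes a rare partner more likely, and it allows several classes of the cover to be merged.

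**Other sources.** We measure difficulty by a variant of the parking recursion on a tree [2]. Good regions that contain partners for all moderately bad ones, with boundaries that avoid the bad ones, appear in [5, 6]. Realising all patterns simultaneously is also the theme of percolation of words [8].

**Rigidity.** As in Mostow's theorem [15], the obstruction is the regularity of boundary maps. An embedding of a sample induces a quasiconformal boundary map, which is nearly affine at small scales on a set of positive measure. There are too few such maps to avoid the holes of an independent sample. The scheme of a structure theorem followed by a count is that of [14], although our structure theorem and count are different. The argument fails in the plane because quasisymmetric maps of the line can be singular [9].

### 1.3. Organisation

Section 2 reduces all samples to one model, and §3 lists some remaining questions. Part 2 proves Theorem 1.2, and Part 3 proves Theorem 1.1(2). These two parts are independent.

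## 2. Notation and preliminaries

A map $f$ is a *quasi-isometric embedding* if, for some $D\ge1$,
$$D^{-1}d(u,v)-D\le d(fu,fv)\le D\,d(u,v)+D\qquad\text{for all }u,v.$$
It is a *quasi-isometry* if its image is also coarsely dense.

**Theorem 2.1 (Whyte [19]).** *A quasi-isometry between non-amenable uniformly discrete spaces of bounded geometry is at bounded distance from a bi-Lipschitz bijection.*

By Borel [10], $\operatorname{Isom}(M)$ contains a torsion-free cocompact lattice. Fix one of its orbits $V\subset M$. This is a non-amenable uniformly discrete space of bounded geometry.

**Lemma 2.2.** *Every sample of $M$ is quasi-isometric to a Bernoulli subset of $V$, with parameter in $(0,1)$, which is a function of the sample.*

*Proof.* For a graph, transport the sample by a fixed bijection from Theorem 2.1. For a Poisson process, partition $M$ into the translates of a bounded measurable fundamental domain. Retain those points of $V$ whose translate meets the process. ∎

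Theorem 1.1(1) follows from Lemma 2.2 and Theorem 1.2, applied with two colours to a Cayley graph of the lattice.

## 3. Further directions

1. *Other lattices.* We do not treat non-uniform lattices or higher rank. In particular, our results do not cover Abért's example $\mathrm{SL}_3(\mathbb Z)$.
2. *Hyperbolic groups.* One may ask which property of the boundary decides the question for a general hyperbolic group.
3. *Intrinsic metrics.* Theorem 1.2 does not preserve adjacency, so it does not compare percolation clusters in their own graph metrics.

# Part 2. Matching colourings of the hyperbolic plane

Fix $p>0$ such that every colour has mass at least $p$ under both laws. Then $|\Sigma|\le1/p$. Throughout this part $b$ is a multiple of $1000$, sufficiently large in terms of $p$, and
$$L=\lceil b^{1/4}\rceil,\qquad K=10^{11}p^{-18}.$$

## 4. Rows, debts and shapes

### 4.1. The ringed tree

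The graph $\mathbb G_b$ has *sites* $(n,i)$, where $n\ge0$ is the *level* and $i\in\mathbb Z/3b^n\mathbb Z$. The site $(n,i)$ is joined to $(n,i\pm1)$ and to its *children* $(n+1,bi+j)$, numbered by $0\le j<b$. Sending $(n,i)$ to the point with polar coordinates $(n\log b,\,2\pi i/3b^n)$ gives the standard quasi-isometry $\mathbb G_b\to\mathbb H^2$.

A *row* is a sequence of distinct consecutive sites on one level, read from left to right. Its *width* $|A|$ is its number of sites. *Cutting* a row at an interior site produces two rows that share this site.

**Definition 4.1 (Debt functions).** Let $\rho$ assign nonnegative integers to sites. A site $u$ is *free* if $\rho(u)=0$, *loaded* if $\rho(u)>0$, and *light* if $\rho(u)\le2$. Write $k(u)$ for the number of its loaded children and $s(u)$ for the sum of $\rho$ over its children. We call $\rho$ a *debt function* if
$$\rho(u)\ge s(u)-1\ \text{ for all }u,\qquad \rho(u)\ge s(u)+Lk(u)\ \text{ whenever }k(u)\ge2. \tag{4.1}$$
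For a row $A$, put $\rho(A)=\sum_{u\in A}\rho(u)$.

A light site has at most one loaded child, whose debt is at most $3$. All children and grandchildren of a free site are light.

**Offspring rows.** Let $u$ be light. Let $u^*$ be its child number $3b/5$ if it has a loaded child with number less than $b/2$, and its child number $2b/5$ otherwise. Every child fewer than $b/10$ places from $u^*$ is free.

If $A$ has distinct light endpoints $u,v$, its *offspring row* $A^+$ consists of the children of $A$ from $u^*$ to $v^*$. If $A$ has $j$ edges, then $A^+$ has between $jb-b/5$ and $jb+b/5$ edges. The first $b/10$ and the last $b/10$ sites of $A^+$ are free.

### 4.2. Clusters and shapes

Divide the loaded sites of $A^+$ into maximal groups in which consecutive members are at most six places apart. Take the row spanned by each group and add one site at each end. The resulting rows are the *clusters below $A$*. They have free endpoints, and at least four further free sites lie between any two of them. A cluster is *crowded* if it contains a loaded site with a loaded sibling.

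**Lemma 4.2 (Cluster bounds).** *Let $B_1,\dots,B_k$ be the clusters below $A$.*

(i) *An uncrowded cluster has at most two loaded sites and width at most $9$. Each site of $A$ is the parent of the first loaded site of at most one uncrowded cluster.*

(ii) *We have*
$$\rho(A)\ge\sum_i\rho(B_i)-|A|+\frac L{18}\sum_{B_i\text{ crowded}}|B_i|. \tag{4.2}$$

*Proof.* Three consecutive loaded sites of a cluster span at most $13$ sites, so two of them are siblings. This gives the first assertion of (i). The second is immediate from the definition of crowding.

A cluster with $j$ loaded sites has width at most $6j$. If it is crowded, at least $\max(1,2\lfloor j/3\rfloor)\ge j/3$ of these sites have a loaded sibling. Summing (4.1) over $A$ gives (ii). ∎

**Definition 4.3 (Shapes).** A *shape* is a row $B$ of width at least $3$, together with a colouring and a debt function on $B$ and its descendants, such that both endpoints are free. We identify shapes that differ only in their location. A shape is *narrow* if $|B|\le9$.

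Every cluster in a coloured graph with a debt function is a shape.

### 4.3. Acceptance

Fix a colouring of $\mathbb G_b$. We define functions $\rho_h$ on the sites, and a relation of *$h$-acceptance* between rows and shapes of equal width, by a joint recursion. A site $u$ is *$h$-free* if $\rho_h(u)=0$. It is *$h$-universal* if, for every narrow shape $B$ with $\rho(B)\le6$, every row of $b/100$ children of $u$ contains a row that $h$-accepts $B$.

Put $\rho_0=0$, and let every row $0$-accept every shape of its width. A row $T$ *$(h+1)$-accepts* a shape $B$, with clusters $B_1,\dots,B_k$ below it, if the following hold.

- **(A1)** The rows $T$ and $B$ have the same sequence of colours.
- **(A2)** The children of $T$ contain rows $T_1,\dots,T_k$, in this order, such that $T_i$ $h$-accepts $B_i$ and all other children of $T$ are $h$-free.
- **(A3)** At least four children lie before $T_1$, after $T_k$, and between consecutive rows $T_i$. The position of $T_i$ among the children of $T$ differs by at most $9b$ from that of $B_i$ among the children of $B$.

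With $k(u)$ and $s(u)$ computed from $\rho_h$, put
$$\rho_{h+1}(u)=\begin{cases}\max(s(u)-1,0),&k(u)\le1\text{ and }u\text{ is }h\text{-universal},\\ s(u)+Lk(u)+3,&\text{otherwise.}\end{cases} \tag{4.3}$$

**Locality.** Each of these notions depends only on the colours of the given site or row and of its descendants. Moreover, $h$-acceptance involves only finitely many levels of the shape. There are countably many such truncations, so all events below are measurable.

**The limit.** A joint induction shows that $\rho_h\le\rho_{h+1}$ and that $(h+1)$-acceptance implies $h$-acceptance. Put $\rho_\infty=\lim_h\rho_h$. We say that $T$ *accepts* $B$ if it $h$-accepts $B$ for every $h$, and define *universal* sites using acceptance in place of $h$-acceptance.

**Lemma 4.4.** *Suppose that $\rho_\infty$ is finite everywhere. Then it is a debt function, and every light site is universal. If $T$ accepts $B$, then (A1)–(A3) hold with rows $T_i$ that accept $B_i$ and with all other children of $T$ free.*

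*Proof.* At a given site and its children, $\rho_h$ is eventually constant, so (4.3) implies (4.1). A light site falls in the first case of (4.3) for every $h$, and is therefore $h$-universal for every $h$.

For a fixed shape, the definitions of universality and acceptance involve only finitely many choices of rows. One choice works for infinitely many $h$, and hence for all $h$ by monotonicity. ∎

## 5. The potential and its contraction

Let the colouring be i.i.d. with law $\mu$ or $\mu'$. For a nonempty set $\mathcal C$ of shapes, let $\rho(\mathcal C)$ be the least debt of a member. A *class* is a nonempty set of shapes of one width. Write $r_h(\mathcal C)$ for the probability that a fixed row of this width $h$-accepts *every* member of $\mathcal C$. The *$h$-potential* of a countable collection of classes is
$$\sum_{\mathcal C}\frac{2^{-\rho(\mathcal C)}}{r_h(\mathcal C)}.$$
Put also $\lambda=2b$ and $\psi_h=\mathbb E\big[\lambda^{\rho_h(u)}\mathbf 1_{\{\rho_h(u)>0\}}\big]$.

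**Proposition 5.1 (Uniform bounds).** *For all $b$ sufficiently large in terms of $p$, the following hold for every $h\ge0$.*

(a) *The narrow shapes have a cover by classes with $h$-potential at most $K$.*

(b) *For each $w\ge3$, the shapes of width $w$ have a cover by classes with $h$-potential at most $b^{2w}$.*

(c) $\psi_h\le e^{-\sqrt b}$.

At $h=0$ we take one class for each width. Assume now that (a)–(c) hold at $h$, and fix the covers in (a) and (b). Let $\delta\le e^{-\sqrt b}$ be the probability that a site is not $h$-free. We prove the three statements at $h+1$. Every lower bound imposed on $b$ will depend only on $p$.

### 5.1. Keeping the clusters in place

**Lemma 5.2 (Product estimate).** *Statement (b) holds at $h+1$. Moreover, the narrow shapes with a crowded cluster below them have a cover with $(h+1)$-potential at most $1$.*

*Proof.* Describe a shape of width $w$ by its sequence of colours and by three pieces of data for each cluster: its position, whether it is crowded, and a class $\mathcal C_i$ containing it. Take $\mathcal C_i$ from cover (a) for an uncrowded cluster, and from cover (b) for a crowded one. The shapes with a given description form a class $\mathcal C$.

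Place each $T_i$ at exactly the position of $B_i$. This satisfies (A3). Independence of disjoint subtrees gives
$$r_{h+1}(\mathcal C)\ge p^w(1-\delta)^{bw}\prod_ir_h(\mathcal C_i)\ge(p/2)^w\prod_ir_h(\mathcal C_i).$$

We bound $2^{-\rho(\mathcal C)}$ by (4.2) and sum over descriptions. There are at most $p^{-w}$ sequences of colours. By Lemma 4.2(i), each of the $w$ sites accounts for at most one uncrowded cluster, in one of $b$ positions. This gives a factor $1+bK$ per site. A crowded cluster may start at each of $bw$ positions, which gives a factor $1+\tau$ per position, where
$$\tau=\sum_{v\ge3}\big(b^2\,2^{-L/18}\big)^v.$$
The potential is therefore at most
$$(4p^{-2})^w(1+bK)^w(1+\tau)^{bw}.$$
Since $\tau$ decays faster than every power of $b$, this is at most $b^{2w}$.

If at least one cluster must be crowded, the last factor becomes $(1+\tau)^{bw}-1$. The sum over $w\le9$ is then at most a constant depending on $p$ times $b^{10}\tau$, which tends to zero. ∎

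### 5.2. Shifting the clusters

Put $m=b/100$. A *zone* is a row divided into $m$ *slots* of $17$ sites. A zone *houses* a narrow shape $B$ if some row starting at the fifth site of a slot $h$-accepts $B$, and all sites of the zone outside this row are $h$-free. For a set $\mathcal G$ of narrow shapes, let $z(\mathcal G)$ be the probability that a fixed zone houses every member of $\mathcal G$. Different members may use different slots.

**Lemma 5.3 (Contraction).** *The narrow shapes have a countable cover by sets $\mathcal G$ with*
$$\sum_{\mathcal G}\frac{2^{-\rho(\mathcal G)}}{z(\mathcal G)}\le5.$$

*Proof.* Put $n=\lfloor\sqrt m\rfloor$. Let $\mathcal C$ be a class of cover (a), and write $r=r_h(\mathcal C)$.

Suppose first that $r\le1/n$. For $1\le i\le n$, let $E_i$ be the event that the row in slot $i$ $h$-accepts all of $\mathcal C$ and the rest of the zone is $h$-free. Then $\mathbb P(E_i)\ge r(1-\delta)^{17m}\ge3r/4$, and $\mathbb P(E_i\cap E_j)\le r^2$ for $i\ne j$. Hence
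$$z(\mathcal C)\ge\tfrac34nr-\tfrac12n^2r^2\ge\tfrac14nr.$$
We keep these classes unchanged. Together they contribute at most $4K/n$.

Now let $N_j$ be the number of classes with $r>1/n$ and $\rho(\mathcal C)=j$. By (a), we have $\sum_j2^{-j}N_j\le K$. For each $j$, merge these classes into at most $N_j/n+1$ sets $\mathcal G$, each a union of at most $n$ classes. The zone houses all of $\mathcal G$ if all its sites are $h$-free and each constituent class is accepted in some slot. Thus
$$z(\mathcal G)\ge1-17m\delta-n(1-1/n)^m\ge\tfrac12.$$
The merged sets contribute at most $2\sum_j2^{-j}(N_j/n+1)\le2K/n+4$. The total is at most $5$ once $n\ge6K$. ∎

**Lemma 5.4.** *Statement (a) holds at $h+1$.*

*Proof.* By Lemma 5.2, it remains to cover the narrow shapes with no crowded cluster below them. Such a shape has $k\le9$ clusters, all narrow. Describe it by its sequence of colours and by sets $\mathcal G_1,\dots,\mathcal G_k$ from Lemma 5.3 that contain its clusters in order. We do not record their positions. Let $\mathcal C$ be the class with this description.

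A row $T$ of the same width has at least $3b$ children, among which we fix nine disjoint zones from left to right. Suppose that $T$ has the prescribed colours, that the $i$th zone houses all of $\mathcal G_i$ for each $i\le k$, and that all children outside these $k$ zones are $h$-free. Then $T$ $(h+1)$-accepts all of $\mathcal C$. Indeed, the slots provide the spacing in (A3), and the condition on positions holds because there are at most $9b$ children. Independence and (4.2) give
$$r_{h+1}(\mathcal C)\ge\tfrac12p^9\prod_iz(\mathcal G_i),\qquad \rho(\mathcal C)\ge\sum_i\rho(\mathcal G_i)-9.$$
Summing over the seven widths, the colours and the sets $\mathcal G_i$, the potential is at most
$$7\cdot2^{10}p^{-18}\sum_{k=0}^95^k\le K-1.\qquad∎$$

### 5.3. The debt recursion

**Lemma 5.5.** *Statement (c) holds at $h+1$.*

*Proof.* Fix a site $u$. In the first case of (4.3), a positive debt comes from a single loaded child. This case contributes at most $b\psi_h/\lambda=\psi_h/2$ to $\psi_{h+1}$.

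For a child $c$, put $W_c=\lambda^{\rho_h(c)+L}$ if $\rho_h(c)>0$, and $W_c=1$ otherwise. In the second case of (4.3), we have $\lambda^{\rho_{h+1}(u)}=\lambda^3\prod_cW_c$. Put $t=\lambda^L\psi_h$. Then $\mathbb EW_c\le1+t$, and $bt\le b\lambda^Le^{-\sqrt b}$ tends to zero as $b\to\infty$. The event $k(u)\ge2$ contributes at most
$$\lambda^3\sum_{k\ge2}\binom bkt^k\le\lambda^3b^2t^2.$$

It remains to treat the failure of $h$-universality. Cover (a) contains at most $64K$ classes with $\rho(\mathcal C)\le6$, and each has $r_h(\mathcal C)\ge1/(64K)$. If $u$ is not $h$-universal, then there are such a class and a row of $b/100$ children in which no subrow $h$-accepts the whole class. There are at most $64Kb$ choices of class and row.

For each choice, fix $b/1000$ disjoint subrows $T$ of the appropriate width. Each satisfies
$$\mathbb E\Big[\mathbf 1_{\{T\text{ does not }h\text{-accept all of }\mathcal C\}}\prod_{c\in T}W_c\Big]\le1-\frac1{64K}+\big((1+t)^9-1\big)\le1-\frac1{128K}.$$
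These random variables are independent of one another and of the remaining $W_c$, whose product has mean at most $(1+t)^b\le3$. Adding the three contributions gives
$$\psi_{h+1}\le\tfrac12\psi_h+b^2\lambda^{2L+3}\psi_h^2+192Kb\lambda^3\exp\Big(-\frac b{128000K}\Big).$$
Since $L\log\lambda=o(\sqrt b)$, each of the last two terms is at most $\frac14e^{-\sqrt b}$ for large $b$. ∎

Lemmas 5.2, 5.4 and 5.5 complete the induction for Proposition 5.1. Monotone convergence gives the form that we need.

**Corollary 5.6.** *Almost surely $\rho_\infty$ is finite everywhere. Each site is free with probability at least $1-e^{-\sqrt b}$.*

## 6. From acceptance to a bi-Lipschitz bijection

**Proposition 6.1 (Transfer).** *Let $x,y$ be colourings of two copies of $\mathbb G_b$. Suppose that, in each copy, $\rho_\infty$ is finite everywhere and the three sites on level zero are free. Then there is a colour-preserving bi-Lipschitz bijection between the copies.*

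The proof is deterministic. Each copy carries its own debt function $\rho_\infty$, and $O(1)$ denotes a quantity bounded in terms of $b$.

### 6.1. A common subdivision

We construct a forest of pairs $(A,A')$, with $A$ a row in the first copy and $A'$ a row in the second. Write $\widehat T$ for the row $T$ extended by one site at each end. There are three kinds of pair.

- In a *gap pair*, each row consists of two or three light sites.
- In a *run pair*, all sites are light and the widths differ by at most $30b$. Each row contains two adjacent free sites, neither of which is an endpoint.
- In a *shape pair*, one row is a shape $B$. The other is $\widehat T$, where $T$ accepts $B$ and the endpoints of $\widehat T$ are free. The shape may lie in either copy.

The roots of the forest are the three gap pairs formed by corresponding edges on level zero. Each pair has an ordered list of *successors*, defined as follows.

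**Successors of a gap pair.** By Lemma 4.2(i), there are at most three clusters below each of $A$ and $A'$. They are narrow and have debt at most $6$.

The first $b/10$ sites of $A'^+$ are free children of a universal site. Divide them into ten rows of width $b/100$. In the second, fourth and sixth, as needed, choose rows $T$ accepting the clusters below $A$, in order. In the same way, use the last $b/10$ sites of $A^+$ to accept the clusters below $A'$.

Cut $A^+$ and $A'^+$ at the endpoints of their clusters and of the rows $\widehat T$, and pair the pieces in order. In $A^+$ the clusters precede the accepting rows, and in $A'^+$ they follow them. Each cluster is therefore paired with its own accepting row. The successors are alternately run pairs and shape pairs, beginning and ending with a run pair.

**Successors of a shape pair.** Take rows $T_i$ for the clusters $B_i$ from Lemma 4.4. Cut $B^+$ at the endpoints of the $B_i$, cut $\widehat T^+$ at the endpoints of the $\widehat T_i$, and pair the pieces in order. Each $B_i$ forms a shape pair with $\widehat T_i$.

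By (A3), the positions of corresponding cut points in the two offspring rows differ by at most $11b$. The same holds for their ends. The remaining pieces consist of free sites and children of free sites, and each contains four consecutive free sites. They therefore form run pairs, which alternate with the shape pairs as before.

**Successors of a run pair.** Choose edges $I\subset A$ and $I'\subset A'$ that join two free interior sites. The rows $I^{++}$ and $I'^{++}$ consist of light sites. Each has between $\frac45b^2-\frac b5$ and $\frac65b^2+\frac b5$ edges.

A row with $E$ edges can be cut into any number between $E/2$ and $E$ of pieces with one or two edges. Cut $I^{++}$ into $\frac7{10}b^2$ such pieces, and $I'^{++}$ into $\frac7{10}b^2+|A|-|A'|$ such pieces. List the edges of $A$ from left to right, replacing $I$ by the pieces of $I^{++}$, and do the same for $A'$. The two lists have equal length. Pairing them in order gives gap pairs.

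### 6.2. Gluing

The *cone* of a row $A$ is the subgraph formed by $A,A^+,A^{++},\dots$ and the parent edges between these rows. Its two *boundary rays* are $u,u^*,u^{**},\dots$, where $u$ is an endpoint of $A$. The *tile* of a pair $(A,A')$ in the first copy is the part of this cone on $A\cup A^+$ for a gap or shape pair, and on $A\cup I^+\cup I^{++}$ for a run pair. We use the same terms in the second copy.

The cone of a pair is the union of its tile and the cones of its successors. Levels increase at least once in every two generations. Hence every site and every edge of either copy lies in a tile.

For $\pi=(A,A')$, define $F_\pi$ on the cone of $A$ as follows. If $u$ is the $i$th site of $A$, or a descendant of that site, then $F_\pi(u)$ is site number $\min(i,|A'|)$ of $A'$. Let $\Delta(\pi)$ be the level of $A'$ minus the level of $A$. The construction has three properties.

- **(P1)** If $\sigma$ is a successor of $\pi$, then $d(F_\sigma,F_\pi)=O(1)$ on the cone of $\sigma$.
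- **(P2)** Only the cone of the first successor meets the left boundary ray of $\pi$. This successor has the same value of $\Delta$ as $\pi$, and its left boundary rays are tails of those of $\pi$. The same holds for the last successor on the right.
- **(P3)** The cones of two successors meet only if the successors are consecutive. In each copy they then meet along a shared boundary ray, and their values of $\Delta$ differ by at most $4$. The same holds for the three roots in cyclic order.

For gap and shape pairs, (P1) follows from the bounded displacement of the cut points. For run pairs, it holds because the $j$th piece lies at or below position $j+O(1)$ in both rows. Property (P2) uses that $I$ and $I'$ are interior edges, and (P3) is immediate from the cutting.

**Lemma 6.2 (Consistency).** *If $u$ lies in the tiles of $\pi_1$ and $\pi_2$, then $d(F_{\pi_1}(u),F_{\pi_2}(u))=O(1)$.*

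*Proof.* A tile occupies at most three levels. If one pair descends from the other, they are therefore at most five generations apart, and (P1) applies.

Otherwise, let $\sigma_1,\sigma_2$ be the first pairs at which their lines of descent differ. By (P3), these are consecutive, say with $\sigma_1$ on the left, and $u$ lies on their shared ray. By (P2), we obtain $\pi_1$ from $\sigma_1$ by always taking the last successor, and $\pi_2$ from $\sigma_2$ by always taking the first.

It follows that $F_{\pi_i}(u)$ is within $O(1)$ of a site on the shared ray in the second copy. The level of this site is the level of $u$ plus $\Delta(\sigma_i)+O(1)$. The bound on $\Delta$ in (P3) finishes the proof. ∎

Put $F(u)=F_\pi(u)$, for any choice of $\pi$ whose tile contains $u$. Every edge lies in a tile, so Lemma 6.2 shows that $F$ is Lipschitz. The same construction gives a Lipschitz map $F'$ in the reverse direction. The widths in every pair differ by $O(1)$, so $F'F$ and $FF'$ move sites by $O(1)$. Thus $F$ is a quasi-isometry with quasi-inverse $F'$.

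### 6.3. Matching the colours

*Proof of Proposition 6.1.* We first construct a colour-preserving injection at bounded distance from $F$.

The interiors of the rows $A^+$, taken over all gap and shape pairs, are disjoint. Indeed, if two of these rows lie on one level, then neither pair descends from the other, and their cones meet only in boundary rays. The same holds in the second copy.

Call a site *copied* if it belongs to the row $B$ or $T$ of a shape pair with $|B|>9$. Such a pair is always a successor of a shape pair. Its rows $B$ and $T$ lie in the interiors of the offspring rows of that predecessor. These rows are therefore pairwise disjoint, and they avoid the interiors of the offspring rows of gap pairs. By (A1), matching $B$ with $T$ in order gives a colour-preserving bijection between the copied sites of the two copies. It is within $O(1)$ of $F$.

Every other site $u$ of the first copy is within $O(1)$ of the row of some gap pair $\gamma(u)$. To see this, note that $u$ lies in the row of a gap pair, the tile of a run pair, or the row of a shape pair. In the second case we use a successor. In the third, $u$ is within $O(1)$ of an endpoint, which also belongs to a run pair.

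Since degrees are bounded, $\gamma$ is at most $2^j$-to-one for some $j=O(1)$. Each gap pair has at least two gap pairs two generations below it, and so at least $2^j$ gap pairs $2j$ generations below it. Replacing the pairs $\gamma(u)$ by suitable such descendants makes $\gamma$ injective and preserves the distance bound.

Write $\gamma(u)=(A,A')$. The left endpoint of $A'$ is universal. Applying this to a monochrome shape with zero debt, we find a site of colour $x(u)$ in the interior of $A'^+$. Send $u$ to that site. The disjointness above shows that the resulting map is injective, and it is within $O(1)$ of $F$.

By symmetry, there is a colour-preserving injection in the reverse direction within $O(1)$ of $F'$. The Schröder–Bernstein construction gives a bijection that agrees at each site with the first injection or with the inverse of the second. It preserves colours and is within $O(1)$ of $F$. A bijective quasi-isometry between graphs is bi-Lipschitz. ∎

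*Proof of Theorem 1.2.* Fix a large $b$. By Theorem 2.1, there are deterministic bi-Lipschitz bijections from $G$ and $G'$ to $\mathbb G_b$. They carry $x$ and $y$ to i.i.d. colourings with the same marginals, so $p$ does not depend on $b$. By Corollary 5.6 and Proposition 6.1, the required bijection exists with probability at least $1-6e^{-\sqrt b}$. Its existence does not depend on $b$, and we let $b\to\infty$. ∎

# Part 3. Rigidity in the other rank one spaces

Assume now that $M\ne\mathbb H^2$. By Lemma 2.2, we may take $X$ and $Y$ to be independent Bernoulli subsets of $V\subset M$. Positive constants $c,C$ may change from line to line.

## 7. The boundary map

### 7.1. Coordinates

Scale $M$ so that its sectional curvatures lie in $[-4,-1]$, with maximum $-1$. Horospherical coordinates identify $M$ with $N\times(0,\infty)$ and $\partial M$ with $N\cup\{\infty\}$, where $N$ is a Carnot group of step at most two. For real hyperbolic space this is the upper half-space model, and $N$ is Euclidean.

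Write $0$ for the identity of $N$, $d_N$ for its Carnot–Carathéodory metric, and $|\cdot|$ for Haar measure. Balls of radius $r$ in $N$ have measure proportional to $r^Q$, and $Q\ge2$ because $M\ne\mathbb H^2$. Balls of radius $t\ge1$ in $M$ have volume comparable to $e^{Qt}$. The curves $t\mapsto(\xi,e^{-t})$ are unit-speed geodesics.

Left translations and dilations of $N$ extend to isometries of $M$. Together with compactness, this gives two standard facts, in which each bound depends only on the other bound and on $M$.

- **(H1)** The distance from $(\xi,r)$ to $(\zeta,r')$ is bounded if and only if $d_N(\xi,\zeta)/r$ and $|\log(r/r')|$ are bounded.
- **(H2)** For distinct $\xi,\zeta\in N$, the three Gromov products of $\xi,\zeta,\infty$ at $z$ are bounded if and only if $z$ is at bounded distance from $(\xi,d_N(\xi,\zeta))$.

Since $M$ is CAT($-1$), the function $e^{-(\cdot|\cdot)_z}$ satisfies the triangle inequality on $M\cup\partial M$; see [16].

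An *affine map* of $N$ is a homomorphism that commutes with dilations, followed by a left translation. We use the following known results.

**Theorem 7.1.** *Let $N$ be a Carnot group with $Q\ge2$, and let $\phi\colon N\to N$ be a homeomorphism. Suppose that there is $H<\infty$ such that, for every $\xi\in N$,*
$$\liminf_{r\to0}\frac{\max\{d_N(\phi\xi,\phi\zeta):d_N(\xi,\zeta)=r\}}{\min\{d_N(\phi\xi,\phi\zeta):d_N(\xi,\zeta)=r\}}\le H.$$
*Then $\phi$ is quasiconformal. Consequently, for almost every $\xi$ there is an invertible affine map $\alpha_\xi$ such that*
$$d_N(\phi\zeta,\alpha_\xi\zeta)=o\big(d_N(\xi,\zeta)\big)\qquad\text{as }\zeta\to\xi. \tag{7.1}$$

The first assertion is due to Heinonen–Koskela [12] in Euclidean space. Balogh–Koskela–Rogovin [4] proved it in a setting that includes Carnot groups; see also [20]. The second assertion is classical in Euclidean space and is due to Pansu [17] in general.

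The hypothesis is usually written with a supremum over the ball and an infimum over its complement. Both are attained on the sphere, because $\phi$ is a homeomorphism and $d_N(\phi\xi,\cdot)$ has no local extremum except at $\phi\xi$.

### 7.2. Regular points

We call $z\in M$ *$R$-regular* if
$$d(w,X)\le R+\sqrt{d(z,w)}\qquad\text{for all }w\in M.$$
The $R$-regular points form a closed set that depends only on $X$.

**Lemma 7.2.** *There is $R$ such that the following holds almost surely. For every $\xi\in N$ and all sufficiently large $n$, at least half of the points $(\xi,e^{-k})$, $1\le k\le n$, are $R$-regular.*

*Proof.* Let $t_0$ be a large integer. For $w\in V$ and an integer $t\ge t_0$, call $(w,t)$ a *hole* if $B(w,t)\cap X=\emptyset$, and call $B(w,t^2)$ its *halo*. A given pair is a hole with probability at most $\exp(-ce^{Qt})$.

If $R$ is large in terms of $t_0$, every point within distance $1$ of a point that is not $R$-regular lies in the halo of a hole. Indeed, suppose that $d(w_0,X)>R+\sqrt{d(z,w_0)}$, and let $a$ be the covering radius of $V$. Take $w\in V$ within $a$ of $w_0$, and $t=\lfloor R-a+\sqrt{d(z,w_0)}\rfloor$.

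Fix $\xi$ and $n$, and suppose that at least $n/2$ of the points $(\xi,e^{-k})$, $1\le k\le n$, lie in halos of holes. The Vitali covering lemma gives disjoint such halos, each containing one of the $n$ points, whose threefold enlargements cover at least $n/2$ of them. An enlarged halo contains at most $7t^2$ of the points, so $\sum_it_i^2\ge n/14$. The corresponding hole events are independent.

For each $t$, at most $Cne^{Qt^2}$ balls $B(w,t^2)$ with $w\in V$ contain one of the $n$ points. Put $\beta=14(Q+2)$. Summing over all families with disjoint halos bounds the probability of our supposition by
$$e^{-\beta n/14}\prod_{t\ge t_0}\Big(1+e^{\beta t^2-ce^{Qt}}\Big)^{Cne^{Qt^2}}\le e^{-(Q+1)n},$$
provided that $t_0$ is large.

A bounded subset of $N$ has a $ce^{-n}$-net with $O(e^{Qn})$ points. If $c$ is small, replacing $\xi$ by the nearest net point moves each of the $n$ points by at most $1$. A union bound and the Borel–Cantelli lemma prove the claim on each bounded set, and hence on $N$. ∎

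From now on we fix $R$ and a realisation $X$ with this property, and say *regular* for $R$-regular.

### 7.3. Quasiconformality

Let $f\colon X\to M$ be a quasi-isometric embedding. Extend it to $M$ by giving each point the value at a nearest point of $X$. The extension is a sublinear quasi-isometric embedding, of the kind whose boundary maps were studied by Cornulier [11]. We need estimates that are uniform over regular base points, so we give the proof.

**Lemma 7.3.** *There are a homeomorphism $\phi$ of $\partial M$ and a constant $C$ such that, for every regular $z$ and all distinct $\xi,\zeta\in\partial M$,*
$$C^{-1}(\xi|\zeta)_z-C\le(\phi\xi|\phi\zeta)_{f(z)}\le C(\xi|\zeta)_z+C.$$

*Proof.* Constants depend only on $M$, $R$ and the constant of the embedding. For $n\ge1$ and $w,w'\in B(z,n)$, regularity gives
$$c\,d(w,w')-C\sqrt n\le d(fw,fw')\le C\,d(w,w')+C\sqrt n. \tag{7.2}$$

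Let $w_n$ be the point at distance $n$ on the ray $[z,\xi)$. Put $y_n=f(w_n)$ and $a_n=d(y_0,y_n)$, and base all Gromov products in the target at $y_0=f(z)$. By (7.2),
$$cn-C\le a_n\le Cn,\qquad d(y_n,y_{n+1})\le C\sqrt{n+1}.$$
Hence $(y_n|y_{n+1})\ge a_n-C\sqrt{n+1}$. The triangle inequality shows that $y_n$ converges to a point $\phi\xi\in\partial M$, with
$$e^{-(y_n|\phi\xi)}\le\sum_{j\ge n}e^{-a_j+C\sqrt{j+1}}\le Ce^{-cn}. \tag{7.3}$$
Two rays to $\xi$ remain at bounded distance, so (7.2) also shows that $\phi\xi$ does not depend on $z$.

Define $w'_n,y'_n,a'_n$ in the same way for $\zeta$, and put $s=(\xi|\zeta)_z$. For $n=\lfloor s\rfloor$, the points $w_n$ and $w_n'$ are at bounded distance, so $(y_n|y'_n)\ge cn-C$. Together with (7.3), this gives the lower bound.

For the upper bound, take any finite $t$ with $1\le t\le(\phi\xi|\phi\zeta)$. Let $m$ be the least index such that $a_j\ge t$ for all $j\ge m$. Then
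$$ct\le m\le Ct,\qquad a_m\le t+C\sqrt t.$$
Consider the sum in (7.3) with $n=m$. For a suitable $C_1$, the terms with $j>C_1t$ total at most $Ce^{-t}$. Each earlier term is at most $e^{-t+C\sqrt t}$. Thus $(y_m|\phi\xi)\ge t-C\sqrt t$.

Choose $m'$ likewise for $\zeta$. The triangle inequality gives $(y_m|y'_{m'})\ge t-C\sqrt t$, and therefore $d(y_m,y'_{m'})\le C\sqrt t$. By (7.2),
$$2ct-2s\le m+m'-2s\le d(w_m,w'_{m'})\le C\sqrt t.$$
Hence $t\le Cs+C$, which proves the upper bound.

The two bounds make $\phi$ continuous and injective. Since $\partial M$ is a sphere, invariance of domain makes $\phi$ a homeomorphism. ∎

**Lemma 7.4.** *Suppose that $\phi(\infty)=\infty$. If $(\xi,r)$ is regular and $d_N(\xi,\zeta)=r$, then*
$$d\Big(f(\xi,r),\big(\phi\xi,\,d_N(\phi\xi,\phi\zeta)\big)\Big)\le C. \tag{7.4}$$
*Moreover, (7.1) holds for almost every $\xi\in N$.*

*Proof.* By (H2), the Gromov products of $\xi,\zeta,\infty$ at $(\xi,r)$ are bounded. Lemma 7.3 bounds those of $\phi\xi,\phi\zeta,\infty$ at $f(\xi,r)$, and (H2) gives (7.4).

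By (H1), all the distances $d_N(\phi\xi,\phi\zeta)$ with $d_N(\xi,\zeta)=r$ are then uniformly comparable. By Lemma 7.2, every $\xi$ has arbitrarily small $r$ for which $(\xi,r)$ is regular. Thus Theorem 7.1 applies. ∎

## 8. Counting boundary maps

### 8.1. An entropy bound

The next lemma gives a short description, to accuracy $r$, of any map that is nearly affine at the larger scale $\ell r$. Its proof uses the chaining argument of Kolmogorov–Tikhomirov [13].

**Lemma 8.1.** *Let $\Lambda\ge1$, $\ell\ge2$ and $0<r<1/\ell$. There is a family $\mathcal K(\Lambda,\ell,r)$ of partially defined maps from $N$ to $N$, of cardinality at most*
$$\exp\big(C_\Lambda(\ell r)^{-Q}\log\ell\big),$$
*with the following property. Let $\phi\colon N\to N$, and let $E\subset N$ be nonempty. Suppose that*

- *$E\cup\phi(E)\subset B_N(0,\Lambda)$, and $\phi|_E$ is $\Lambda$-Lipschitz;*
- *for each $\xi\in E$, the map $\phi$ is within $r$ of a $\Lambda$-Lipschitz affine map on $B_N(\xi,2\ell r)$.*

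*Then some $\kappa\in\mathcal K(\Lambda,\ell,r)$ is within $2r$ of $\phi$ on its domain, and this domain contains $E$ and lies in the $2\ell r$-neighbourhood of $E$.*

*Proof.* Constants depend only on $N$ and $\Lambda$. Put $s=\ell r$, and let $J$ be the least integer with $2^Js\ge1$. For $0\le j\le J$, fix a maximal $2^js$-separated subset of $N\times N$ in the maximum metric. Let $S_j$ consist of its points within $2^js$ of the graph of $\phi|_E$. The Lipschitz bound gives $\#S_j\le C(2^js)^{-Q}$.

There are boundedly many possibilities for $S_J$. Each point of $S_j$ lies within $3\cdot2^js$ of $S_{j+1}$. Given $S_{j+1}$, there are therefore at most $\exp(C\,\#S_{j+1})$ possibilities for $S_j$. Multiplying these bounds leaves at most $\exp(Cs^{-Q})$ possibilities for $S_0$.

Let $(\omega,\omega')\in S_0$. By hypothesis, $\phi$ is within $r$ on $B_N(\omega,s)$ of a $\Lambda$-Lipschitz affine map $\alpha$ with $d_N(\alpha\omega,\omega')\le(\Lambda+2)s$. Translate $\omega$ and $\omega'$ to $0$ and dilate by $1/s$. The translation and linear parts of all such maps then lie in a fixed bounded subset of a finite-dimensional space.

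In exponential coordinates, the maps depend polynomially on these parameters. On bounded sets, $d_N$ is at most a constant times the square root of the Euclidean distance. Hence a fixed list of at most $\ell^C$ maps approximates them all within $1/\ell$ on the unit ball.

For each point of $S_0$, record a member of this list and undo the normalisation. The resulting map is within $2r$ of $\phi$ on $B_N(\omega,s)$. Define $\kappa$ on the union of these balls, using a fixed ordering to choose between overlapping ones. The number of possible outcomes is at most $\exp(Cs^{-Q}\log\ell)$. ∎

### 8.2. Completion of the classification

*Proof of Theorem 1.1(2).* The set $X$ is fixed as in §7.2, and probabilities refer to $Y$. We define a countable family of unlikely events, and then show that an embedding forces infinitely many of them to occur.

*The unlikely events.* Let $U$ be the stabiliser of $o=(0,1)$ in $\operatorname{Isom}(M)$. It is a compact Lie group that acts transitively on $\partial M$. By the curvature bound, an element at distance $\varepsilon$ from the identity moves $B(o,2k)$ by at most $C\varepsilon e^{4k}$. There is thus a set $U_k\subset U$ of at most $e^{Ck}$ elements that approximates every element of $U$ within distance $1$ on $B(o,2k)$.

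Fix an integer $\Lambda\ge1$. We choose $\ell=\ell(\Lambda)$ below. For $r=e^{-k}<1/\ell$ and $\kappa\in\mathcal K(\Lambda,\ell,r)$, put
$$P(\kappa)=\big\{(\kappa\zeta,r):\zeta\in\operatorname{dom}\kappa,\ (\zeta,r)\text{ is regular}\big\}\subset M.$$
This set does not depend on $Y$. Let $\mathcal E_k(\Lambda)$ be the event that there are $\kappa\in\mathcal K(\Lambda,\ell,r)$ and $g\in U_k$ such that

- $P(\kappa)$ contains a $1$-separated set of at least $r^{-Q}/\Lambda$ points;
- every point of $gP(\kappa)$ is within $\Lambda$ of $Y$.

Fix $\kappa$ and $g$ satisfying the first condition. At least $c_\Lambda r^{-Q}$ points of $gP(\kappa)$ have disjoint $\Lambda$-balls. Each ball contains boundedly many points of $V$, so these balls miss $Y$ independently, each with probability at least $c_\Lambda$. A union bound gives
$$\mathbb P\big(\mathcal E_k(\Lambda)\big)\le\exp\Big(Ck+\big(C_\Lambda\ell^{-Q}\log\ell-c_\Lambda^2\big)e^{Qk}\Big).$$
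Choose $\ell$ so large that the coefficient of $e^{Qk}$ is negative. By the Borel–Cantelli lemma, almost surely, for every $\Lambda$ only finitely many events $\mathcal E_k(\Lambda)$ occur.

*An embedding forces these events.* Suppose that $f\colon X\to Y$ is a quasi-isometric embedding. Choose $g\in U$ so that the boundary map $\phi$ of $g^{-1}f$ fixes $\infty$.

By Lemma 7.4 and Egorov's theorem, there is a compact set $E\subset N$ of positive measure on which (7.1) holds uniformly and the maps $\alpha_\xi$ are uniformly bi-Lipschitz. After passing to a subset of small diameter and positive measure, $\phi|_E$ is bi-Lipschitz. The constants below depend on $f$ and $E$, but not on $\Lambda$ or $\ell$.

Put $E_r=\{\xi\in E:(\xi,r)\text{ is regular}\}$. Lemma 7.2 and Fatou's lemma give
$$\liminf_{n\to\infty}\frac1n\sum_{k=1}^n|E_{e^{-k}}|\ge\tfrac12|E|.$$
Hence $|\phi(E_r)|\ge c$ for infinitely many $r=e^{-k}$.

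Let $\Lambda$ be large and let $\ell=\ell(\Lambda)$. For all sufficiently small $r$ in this sequence, the uniformity in (7.1) allows us to apply Lemma 8.1. Let $\kappa$ be the resulting map. The $2r$-neighbourhood of $\kappa(E_r)$ contains $\phi(E_r)$. By (H1) and a volume comparison, $P(\kappa)$ contains a $1$-separated set of at least $c_0r^{-Q}$ points.

Now let $\zeta\in\operatorname{dom}\kappa$ with $(\zeta,r)$ regular, and choose $\zeta'$ with $d_N(\zeta,\zeta')=r$. Both points lie within $(2\ell+1)r$ of some $\xi\in E$. Since $\ell$ is fixed, (7.1) gives
$$d_N(\phi\zeta,\phi\zeta')=d_N(\alpha_\xi\zeta,\alpha_\xi\zeta')+o(r),$$
uniformly in $\zeta$. For small $r$ this distance lies between $cr$ and $Cr$. By (7.4) and (H1), the point $(\kappa\zeta,r)$ is within a constant $C_0$ of $g^{-1}f(\zeta,r)$, which belongs to $g^{-1}Y$.

Thus every point of $gP(\kappa)$ is within $C_0$ of $Y$. For large $k$ we have $P(\kappa)\subset B(o,2k)$, so replacing $g$ by an element of $U_k$ increases this distance by at most $1$.

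The constants $c_0$ and $C_0$ do not depend on $\Lambda$. We may therefore take $\Lambda\ge\max(1/c_0,\,C_0+1)$, and then $\mathcal E_k(\Lambda)$ occurs for infinitely many $k$. This has probability zero, which completes the proof. ∎
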